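\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\M}{\mathcal M}
\newcommand{\F}{\mathcal F}

\begin{document}

\title[Holomorphic discs and Mori's bound]{Holomorphic discs obey Mori's bound on manifolds of general type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Mori's inequality $K_X\cdot C\ge (n+1)(g-1)$ can be achieved on every $n$-dimensional manifold of general type, provided that algebraic curves are replaced by holomorphic discs. The constant is optimal: no manifold carries jet metrics which are more negatively curved than those of a ball quotient. Next, on any compact K\"ahler manifold, we realize complete intersection classes by discs whose Euler characteristic is linear, instead of quadratic, in the degree. This gives a length estimate at the boundary of the nef cone, whatever the sign of $K_X$. In particular, the obstruction to jet differentials found by Diverio and Rousseau, when it is given by a smooth foliation by curves over a hyperbolic manifold, always comes with a holomorphic bidisc.
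\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a compact K\"ahler manifold of dimension $n$ and $\Delta\subset\mathbb C$ the unit disc. Given a \emph{disc} in $X$, that is a holomorphic map $f\colon\Delta\to X$, and a smooth closed real $(1,1)$-form $B$, set
$$
T_f(B,r)=\int_{|z|<r}\log\frac{r^2}{|z|^2}\,f^*B,\qquad L(r)=\log\frac1{1-r^2}.
$$
If $f$ is the universal covering of the normalization of a compact curve $C\subset X$ of geometric genus $g\ge2$, then
\begin{equation}\label{curve}
T_f(B,r)=\frac{B\cdot C}{g-1}\,L(r)+O(1).
\end{equation}
So, for an arbitrary disc, $T_f(B,r)$ plays the role of the degree and $L(r)$ that of $g-1$.

\begin{definition}
The \emph{disc slope} of $B$ is
$$
\sigma(B)=\limsup_{r\to1}\ \sup_{f\colon\Delta\to X}\frac{T_f(B,r)}{L(r)}\in[0,+\infty].
$$
It depends only on the class of $B$ in $H^{1,1}(X,\mathbb R)$. We use the same letter for a form and its class, and for a line bundle and its first Chern class.
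\end{definition}

The jet techniques of Green--Griffiths and Demailly \cite{Dem97} can be seen as a way of bounding $\sigma$ from above. It was recently shown that, with jet metrics, nothing is lost in the process.

\begin{theorem}[Rettaroli {\cite[Theorems B, C and formula (3)]{Ret26}}]\label{ret}
Let $X$ be hyperbolic and $\omega$ a K\"ahler form. Then $2/\sigma(\omega)$ is the supremum of the numbers $\delta$ for which the tautological bundle on some stage $(X_k,V_k)$ of the Demailly--Semple tower has a metric with quasi-plurisubharmonic weights, smooth on regular jets, whose curvature along $V_k$ exceeds $\delta\omega$ by a positive definite form.
\end{theorem}

We are interested here in the limits of the method, and thus in bounds from \emph{below}: we want to construct discs of large degree. Diverio and Rousseau \cite{DR13} found a limit of a qualitative kind. Among compact quotients of bounded symmetric domains, only ball quotients have enough jet differentials; in higher rank the Green--Griffiths locus is the whole manifold. One is led to ask whether the ball is extremal among \emph{all} manifolds of general type, and what is left of the polydiscs of higher rank when there is no symmetric domain at hand.

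When $K_X$ is negative the model is Mori's theorem \cite{Mor79}: through every point of a Fano manifold there is a rational curve with $-K_X\cdot C\le n+1$, that is
\begin{equation}\label{mori}
K_X\cdot C\ge(n+1)(g-1),
\end{equation}
and $\mathbb P^n$ shows that the constant is optimal. On a manifold of general type there is usually no algebraic curve satisfying (\ref{mori}), see Example \ref{hypersurfaces}. Our first result is that there are always discs which do.

\begin{theorem}\label{main}
Let $X$ be a projective manifold of general type of dimension $n$. Then,
$$
\sigma(K_X)\ge n+1.
$$
Equality holds for compact quotients of the ball $\mathbb B^n$.
\end{theorem}

By Theorem \ref{ret}, if $X$ is hyperbolic and $\omega\in c_1(K_X)$, no jet metric of any order has a curvature constant larger than $2/(n+1)$. On a ball quotient this value is already given by the Bergman metric.

Theorem \ref{main} says nothing about the homology class of the discs. The second result allows us to prescribe it, and needs no assumption on $K_X$.

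\begin{theorem}\label{classes}
Let $X$ be a compact K\"ahler manifold of dimension $n$, and $\omega$ a K\"ahler class such that $\omega-K_X$ is nef. Then, for every $B\in H^{1,1}(X,\mathbb R)$,
$$
\sigma(B)\ge n\,\frac{B\cdot\omega^{n-1}}{\omega^n}.
$$
\end{theorem}

Observe that $B$ is not required to be positive. For $X$ hyperbolic, the theorem says exactly that $n\,\omega^{n-1}/\omega^n$ is the class of a stationary probability measure on the space of discs (Proposition \ref{stationary}). In other words, the class $\omega^{n-1}$ is represented by a generalized curve with $g-1=\omega^n/n$, and its multiples by generalized curves of proportional Euler characteristic. For the algebraic curves cut out by divisors in $|m\omega|$, on the contrary, the ratio of the genus to the degree tends to infinity with $m$.

This uniformity makes it possible to reach the boundary of the nef cone.

\begin{corollary}\label{null}
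Let $X$ be a compact K\"ahler manifold of dimension $n$, $\theta$ a nef class and $\kappa$ a K\"ahler class.
\begin{enumerate}
\item If $\theta$ has numerical dimension $\nu<n$ and $\kappa-K_X$ is nef, then $\sigma(\kappa-t\theta)\ge n-\nu$ for all $t\in\mathbb R$.
\item The class $\theta$ fails to be K\"ahler if and only if $\inf_{t>0}\sigma(\kappa-t\theta)>0$.
\end{enumerate}
\end{corollary}

Thus, on a hyperbolic manifold, a nef class of numerical dimension $\nu<n$ vanishes on a generalized curve of canonical degree at least $(n-\nu)(g-1)$, even if it is positive on all algebraic curves. For surfaces we get a length estimate on the whole cone of curves.

\begin{corollary}\label{surfaces}
Let $X$ be a surface with $K_X$ ample. Then $\sigma(B)\ge B\cdot\gamma/K_X\cdot\gamma$ for every class $B$ and every pseudoeffective class $\gamma\ne0$. In particular, $K_X-B$ is nef as soon as $\sigma(B)\le1$.
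\end{corollary}

Finally, we come back to jet differentials. In rank one, the criterion of \cite{DR13} reads as follows: if $\pi\colon Z\to X$ is a surjective morphism, $\F$ is a smooth foliation by curves on $Z$ with $d\pi|_{T_\F}$ injective, and $K_\F$ is not big, then the Green--Griffiths locus $GG(X)$ is all of $X$. It is applied there with $Z=X$ for polydisc quotients, and with $Z$ equal to Mok's characteristic bundle for irreducible domains. In both cases $K_\F$ is $\pi$-ample, and the leaves move inside bidiscs. We show that the bidiscs are not an accident of these examples.

\begin{theorem}\label{bidisc}
Let $\pi\colon Z\to X$ be a morphism of projective manifolds, with $X$ hyperbolic. Let $\F$ be a smooth foliation by curves on $Z$ such that $d\pi|_{T_\F}$ is injective at every point and $K_\F$ is $\pi$-ample. Then, exactly one of the following holds.
\begin{enumerate}
\item The line bundle $K_\F$ is ample.
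\item There is a holomorphic map $\Phi\colon\Delta\times\Delta\to Z$ such that each $\Phi(\cdot,w)$ is the universal covering of a leaf, and the disc $f=\pi\circ\Phi(0,\cdot)$ satisfies $\limsup_{r\to1}T_f(\omega,r)/L(r)>0$, where $\omega$ is a K\"ahler form on $X$.
\end{enumerate}
In the second case, $f(\Delta)\subset GG(X)$.
\end{theorem}

Let us say what we owe to earlier work. The idea of maximizing a functional on the space of discs, and of tracing its second variation along a holomorphic frame which is unitary on the boundary, comes from OpenAI's proof that compact hyperbolic K\"ahler manifolds have ample canonical bundle \cite{Ope26} (see also \cite{Iwa26}). Such frames, controlled by a Green potential, also appear in the work of Du, Guo and Xie on Fano manifolds \cite{DGX26}. Functionals of the shape used for Theorem \ref{main} are considered by Zhang \cite{Zha26}, and Proposition \ref{extremal} below is a variant, allowing rational curves, of the inequalities of \cite{Ope26,Zha26}.

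The closest result is the estimate $K_X^n\ge\bigl((n+1)/D\bigr)^n\,\omega^n$ for hyperbolic manifolds, where $D=\sup_f|f'(0)|^2_\omega$, see \cite{QT26}. For $\omega\in c_1(K_X)$ it gives $D\ge n+1$, that is a large derivative at one point of one disc. Since $\sigma(\omega)\le D$, Theorem \ref{main} is stronger: it says that this speed can be kept up, on average, over arbitrarily large hyperbolic distances. What is new here is this passage to the asymptotic invariant $\sigma$, which is the one seen by cohomology and by jets of high order.

\section{Deformations of discs of finite area}\label{deformations}

We first fix the notation. We put $dd^c=\frac i{2\pi}\partial\bar\partial$. If $B=\frac i{2\pi}\sum b_{jk}\,dz_j\wedge d\bar z_k$, we write $B(v)=\sum b_{jk}v_j\bar v_k$. In this section $\omega$ is a fixed K\"ahler form, $|v|^2=\omega(v)$, and $-\Ric(\omega)=dd^c\log\det(\omega_{jk})$ represents $K_X$. We call $\M_r$ the mean value over the circle $|z|=r$, and $A_f(B,r)=\int_{|z|<r}f^*B$. Thus,
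$$
T_f(B,r)=2\int_0^rA_f(B,s)\,\frac{ds}s,\qquad T_f(dd^cu,r)=\M_r(u\circ f)-u(f(0)).
$$
In particular $T_f(\omega,r)$ is a convex function of $\log r$. We allow the value $r=1$.

We shall use two standard facts about holomorphic curves, see \cite[Chapter 4]{MS12}. First, there are $\varepsilon_0,C_0>0$ such that a holomorphic map of area at most $\varepsilon_0$ on $\{|z-a|<\rho\}$ satisfies $|f'(a)|\le C_0/\rho$. Second, a sequence of discs $f_j$ with locally bounded area has a subsequence which converges to a disc $f$, locally uniformly outside a discrete set of points $p$, and for every closed form $B$
\begin{equation}\label{gromov}
f_j^*B\longrightarrow f^*B+\sum_p(B\cdot C_p)\,\delta_p
\end{equation}
as measures, where each $C_p$ is a sum of rational curves.

\begin{remark}\label{compactness}
One has $A_f(\omega,s)\le T_f(\omega,r)/\log(r^2/s^2)$ for $s<r$. Hence a bound on $T_{f}(\omega,r)$ gives a bound on $|f'|$ near the origin. If $T_{f_j}(\omega,1)$ is bounded, then (\ref{gromov}) applies and the convergence is uniform near the origin.
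\end{remark}

Let $G(a,z)=\log\left|\frac{1-\bar az}{z-a}\right|^2$, and let $\lambda$ be the Lebesgue measure. For a function or a section $h$ on $\Delta$, set
$$
[h]_p=\sup_{a\in\Delta}\left(\int_\Delta G(a,z)\,|h(z)|^p\,d\lambda(z)\right)^{1/p},\qquad p=1,2.
$$
By the Cauchy--Schwarz inequality, $[hk]_1\le[h]_2[k]_2$.

\begin{lemma}\label{carleson}
Let $f$ be a disc of finite area, and $f_s(z)=f(sz)$. Then $[f_s']_2$ is bounded independently of $s\in(0,1)$.
\end{lemma}

\begin{proof}
The area of a thin enough annulus along the boundary is less than $\varepsilon_0$, so that $|f'(z)|\le C/(1-|z|^2)$ on $\Delta$. The same bound holds for $f_s$. By conformal invariance it controls the integral of $G(a,\cdot)|f_s'|^2$ over $\{G(a,\cdot)\ge1\}$, uniformly in $a$. The rest of the integral is controlled by the area.
\end{proof}

Next, let $g$ be a disc which is holomorphic near $\overline\Delta$. By the Wiener--Masani factorization (see \cite[Theorem 8.1.1]{PS86} for the smooth case), $g^*T_X$ has a frame $u_1,\dots,u_n$, smooth on $\overline\Delta$, holomorphic on $\Delta$ and orthonormal on $\partial\Delta$. We call it a \emph{unitary frame}. The function $h=\log\det\bigl(\langle u_i,u_k\rangle_\omega\bigr)$ vanishes on $\partial\Delta$ and $dd^ch=-g^*\Ric(\omega)$. Therefore,
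\begin{equation}\label{det}
\M_r(h)=-\bigl(T_g(-\Ric(\omega),1)-T_g(-\Ric(\omega),r)\bigr),\qquad0\le r\le1.
\end{equation}

We need to integrate the fields $zu_i$ into families of discs of a definite size. The tool is Wolff's estimate from the proof of the corona theorem.

\begin{lemma}\label{wolff}
For functions in $C^\infty(\overline\Delta,\mathbb C^n)$, put
$$
\|w\|=\sup|w|+[\nabla w]_2,\qquad\|\varphi\|_*=[\varphi]_2+[\partial\varphi/\partial z]_1.
$$
For every $\varphi$ there exists $w$ with $\partial w/\partial\bar z=\varphi$, $w(0)=0$ and $\|w\|\le C\|\varphi\|_*$, where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
Wolff's theorem \cite[Chapter VIII, Theorem 2.2]{Gar81} says that if $|\varphi|^2\log\frac1{|z|}\,d\lambda$ and $|\partial\varphi/\partial z|\log\frac1{|z|}\,d\lambda$ are Carleson measures with constants $B_1,B_2$, then there is a solution, continuous on $\overline\Delta$, with $\sup_{\partial\Delta}|w|\le C(\sqrt{B_1}+B_2)$. The inequality $G(a,z)\ge(1-|a|^2)(1-|z|^2)/|1-\bar az|^2$, together with the choice $a=0$ near the origin, gives $\sqrt{B_1}+B_2\le C\|\varphi\|_*$. This solution differs from a smooth one by an element of the disc algebra. Approximating the latter by a polynomial, we may suppose $w$ smooth on $\overline\Delta$.

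The Laplacian of $w$ is $4\,\partial\varphi/\partial z$, so Green's formula gives $\sup_\Delta|w|\le C\|\varphi\|_*$. The Laplacian of $|w|^2$ is at least $2|\nabla w|^2-8|w||\partial\varphi/\partial z|$, and Green's formula again gives $[\nabla w]_2\le C\|\varphi\|_*$. It remains to subtract $w(0)$.
\end{proof}

\begin{proposition}\label{families}
For every $\Lambda>0$ there is $\rho>0$ with the following property. Let $g$ be holomorphic near $\overline\Delta$ with $[g']_2\le\Lambda$, and let $u_i$ be a member of a unitary frame. Then there is a holomorphic map $F\colon\{|s|<\rho\}\times\Delta\to X$ with
$$
F(0,z)=g(z),\qquad F(s,0)=g(0),\qquad\partial_sF(0,z)=z\,u_i(z),
$$
such that for every closed real $(1,1)$-form $B$, $0<r\le1$ and $0<\tau<\rho$,
\begin{equation}\label{variation}
\frac1{2\pi}\int_0^{2\pi}T_{F(\tau e^{i\alpha},\cdot)}(B,r)\,d\alpha=T_g(B,r)+\tau^2r^2\,\M_r\bigl(B(u_i)\bigr)+O(\tau^3).
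\end{equation}
The implied constant depends only on $X,\omega,B$ and $\Lambda$.
\end{proposition}

\begin{proof}
All constants below depend only on $X,\omega,\Lambda$.

\smallskip\noindent\emph{Bounds for the frame.} The curvature of $T_X$ is bounded, so $dd^c\log|u_k|^2\ge-Cg^*\omega$. As $\log|u_k|^2=0$ on $\partial\Delta$, Green's formula gives $|u_k|\le C$. The same argument bounds the dual frame. Moreover, $\partial_z\partial_{\bar z}|u_k|^2\ge|\nabla u_k|^2-C|g'|^2$ for the Chern connection, whence $[\nabla u_k]_2\le C$.

\smallskip\noindent\emph{The equation.} Take finitely many charts $z_\beta$ and a subordinate partition of unity $\eta_\beta$. For $y$ close to $x$, put
$$
\ell(x,y)=\sum_\beta\eta_\beta(x)\,(dz_\beta)_x^{-1}\bigl(z_\beta(y)-z_\beta(x)\bigr)\in T_{X,x}.
$$
This is holomorphic in $y$, with differential the identity at $y=x$. Inverting it, we get a smooth map $e$ from a neighbourhood of the zero section of $T_X$ to $X$, holomorphic on each fibre. By the chain rule, if $\zeta$ is a small section of $g^*T_X$, then $e(\zeta)$ is holomorphic if and only if
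\begin{equation}\label{equation}
\partial\zeta/\partial\bar z=E(\zeta)\,\overline{g'},\qquad\text{where }E(\xi)=(\bar\partial_x\ell)(x,e(\xi))\text{ for }\xi\in T_{X,x}.
\end{equation}
In coordinates $\ell(x,y)=y-x+\sum(y-x)_j(y-x)_k\,Q_{jk}(x,y)$, with $Q_{jk}$ smooth and holomorphic in $y$. So $E$ is holomorphic on the fibres and $E(\xi)=O(|\xi|^2)$. By the Cauchy estimates, $E(\xi)=\sum_{k\ge2}E_k(\xi,\dots,\xi)$, where the $E_k$ are smooth tensors with $|E_k|+|\nabla E_k|\le C^k$.

Write $\zeta=\sum w^lu_l$, with $w=(w^1,\dots,w^n)$. Equation (\ref{equation}) becomes
$$
\partial w/\partial\bar z=\sum_{k\ge2}N_k(w,\dots,w),
$$
for $k$-linear maps $N_k(z)$ depending smoothly on $z\in\overline\Delta$. Since $g'$ is holomorphic, the covariant derivative of $\overline{g'}$ along $\partial/\partial z$ is zero. Hence
$$
|N_k|\le C^k|g'|,\qquad|\partial N_k/\partial z|\le C^k|g'|\Bigl(|g'|+\sum_l|\nabla u_l|\Bigr),
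$$
and the Cauchy--Schwarz inequality gives
\begin{equation}\label{multilinear}
\|N_k(w_1,\dots,w_k)\|_*\le C^k\|w_1\|\cdots\|w_k\|.
\end{equation}

\smallskip\noindent\emph{The solution.} We look for $w=\sum_{j\ge1}s^jw_j$, where $w_1$ is $z$ times the $i$-th basis vector. For $j\ge2$, we solve inductively
$$
\partial w_j/\partial\bar z=\sum_{k\ge2}\ \sum_{j_1+\dots+j_k=j}N_k(w_{j_1},\dots,w_{j_k}),\qquad w_j(0)=0,
$$
by Lemma \ref{wolff}. By (\ref{multilinear}), the series $\sum\|w_j\|s^j$ is majorized term by term by the solution $y(s)$ of $y=\|w_1\|s+\sum_{k\ge2}C^ky^k$, $y(0)=0$. The latter is holomorphic near $0$ by the implicit function theorem. So there is $\rho>0$ such that, for $|s|\le2\rho$, the series $w$ converges for $\|\cdot\|$ and $\zeta$ stays in the domain where the expansion of $E$ is valid.

The map $F=e(\zeta)$ is continuous and holomorphic in $s$. In the variable $z$ it is locally of class $W^{1,2}$, and $\bar\partial F=0$. It is therefore holomorphic, and it satisfies the three stated identities.

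Finally, write $F^*B=dd^c\phi$ on the bidisc. For $r<1$ we have $T_{F(s,\cdot)}(B,r)=\M_r(\phi(s,\cdot))-\phi(s,0)$, and since $\partial_sF(s,0)=0$,
$$
\partial_s\partial_{\bar s}\,T_{F(s,\cdot)}(B,r)=\M_r\bigl(B(\partial_sF)\bigr)=r^2\,\M_r\bigl(B(u_i)\bigr)+O(|s|).
$$
The error is uniform, by the Cauchy estimates for $w$ in the variable $s$. Jensen's formula gives (\ref{variation}) for $r<1$. We let $r\to1$, by monotone convergence for $B=\omega$, and then by dominated convergence for any $B$.
\end{proof}

We can now state what we need about extremal discs. Fix $x\in X$, and let $\mathcal D_x$ be the set of discs with $f(0)=x$ and $T_f(\omega,1)<\infty$.

\begin{proposition}[Compare with \cite{Ope26,Zha26}]\label{extremal}
\leavevmode
\begin{enumerate}
\item Suppose that the set $\{f'(0)\}\subset T_{X,x}$, where $f$ runs through all discs centred at $x$, is bounded. Let $\psi$ be smooth and strictly plurisubharmonic near its closure, and let $f$ maximize $\psi(f'(0))-T_f(\omega,1)$ on $\mathcal D_x$. Then, with $\xi=f'(0)$ and in unitary coordinates on $T_{X,x}$,
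$$
2A_f(\omega,1)\le d\psi_\xi(\xi),\qquad T_f(-\Ric(\omega),1)\ge\log\det\bigl(\psi_{j\bar k}(\xi)\bigr).
$$
\item Let $\chi$ be a K\"ahler form with $\chi^n\ge e^a\omega^n$ pointwise, let $0<r<1$, and let $f$ maximize $T_f(\chi,r)-T_f(\omega,1)$ on $\mathcal D_x$. Then,
$$
T_f(-\Ric(\omega),1)-T_f(-\Ric(\omega),r)\ge a-n\log\frac1{r^2}.
$$
\end{enumerate}
\end{proposition}

\begin{proof}
Call $J$ the functional. Dividing the inequality $J(f_s)\le J(f)$ by $\log(1/s)$ and letting $s\to1$, we get $2A_f(\omega,1)\le d\psi_\xi(\xi)$ in the first case, and $A_f(\omega,1)\le A_f(\chi,r)$ in the second. So $f$ has finite area. By Lemma \ref{carleson}, Proposition \ref{families} applies to all the discs $g=f_s$ with the same constants. Note that $J(g)\to J(f)$ as $s\to1$.

Let $F$ be the family attached to $u_i$. In the first case, $\partial_zF(\cdot,0)$ is a bounded holomorphic map to $T_{X,x}$, with derivative $u_i(0)$ at the origin. Put
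$$
Q_i=\sum_{j,k}\psi_{j\bar k}(g'(0))\,u_i^j(0)\overline{u_i^k(0)}\quad\text{in case (1)},\qquad Q_i=r^2\,\M_r\bigl(\chi(u_i)\bigr)\quad\text{in case (2)}.
$$
By (\ref{variation}), the mean value of $J$ over the discs $F(\tau e^{i\alpha},\cdot)$ is
$$
J(g)+\tau^2(Q_i-1)+O(\tau^3),
$$
and it is at most $J(f)$. Letting first $s\to1$ and then $\tau\to0$, we obtain $\limsup_{s\to1}\frac1n\sum_iQ_i\le1$.

On the other hand, the trace of a positive Hermitian matrix is at least $n$ times the $n$-th root of its determinant. Using also the convexity of the exponential in the second case, we find that $n\log\bigl(\frac1n\sum Q_i\bigr)$ is at least
$$
\log\det\bigl(\psi_{j\bar k}(g'(0))\bigr)+h(0),\qquad\text{respectively}\qquad n\log r^2+a+\M_r(h).
$$
We conclude by (\ref{det}), letting $s\to1$.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{classes}}

For the first theorem we push the derivative at the origin towards the boundary of the Kobayashi indicatrix. Proposition \ref{extremal} then bounds the canonical degree from below and the area from above. The second bound tells us at which radius the degree has been reached.

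\begin{proof}[Proof of Theorem \ref{main}]
We may suppose $\sigma(K_X)<\infty$. By Kodaira's lemma, write $mK_X=A+E$ with $A$ ample and $E$ effective. Fix a K\"ahler form $\omega\in c_1(A)$ and a point $x\notin E$. By the First Main Theorem, $T_f(E,r)$ is bounded from below, uniformly for discs centred at $x$. So there is $C_1$ such that all these discs satisfy
\begin{equation}\label{growth}
T_f(\omega,r)\le C_1L(r)+C_1,\qquad0<r<1.
\end{equation}
By Remark \ref{compactness}, the number $a_0=\sup\{|f'(0)|^2\mid f(0)=x\}>0$ is finite.

Fix $b>C_1$. For $a_0<a<a_0+1$, consider on $\mathcal D_x$ the functional
$$
J_a(f)=\psi(f'(0))-T_f(\omega,1),\qquad\psi(\xi)=-b\log(a-|\xi|^2).
$$
Its first term is bounded. Hence $T_f(\omega,1)$ is bounded along a maximizing sequence, and by Remark \ref{compactness} and Fatou's lemma there is a maximizer $f^a$. Put $\varepsilon=a-|(f^a)'(0)|^2$.

We claim that $\varepsilon\to0$ as $a\to a_0$. Indeed, test $J_a$ on $f_s$, where $1-s^2=a-a_0$ and $|f'(0)|^2$ is arbitrarily close to $a_0$. By (\ref{growth}),
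$$
b\log\frac1\varepsilon\ge\max J_a\ge(b-C_1)\log\frac1{a-a_0}-b\log(1+a_0)-C_1,
$$
and the right hand side tends to $+\infty$.

Now, $\det(\psi_{j\bar k})=b^na\,(a-|\xi|^2)^{-n-1}$. Proposition \ref{extremal} gives
$$
A_{f^a}(\omega,1)\le\frac{ba_0}\varepsilon,\qquad T_{f^a}(-\Ric(\omega),1)\ge(n+1)\log\frac1\varepsilon+\log(b^na_0).
$$
Take $r=1-\varepsilon$. By the first inequality, $T_{f^a}(\omega,1)-T_{f^a}(\omega,r)$ is bounded as $a\to a_0$. Since $-\Ric(\omega)\le C\omega$ and $L(r)=\log(1/\varepsilon)+O(1)$, the second one yields
$$
T_{f^a}(K_X,r)\ge(n+1)L(r)-O(1).
$$
Thus, $\sigma(K_X)\ge n+1$.

On a ball quotient, $K_X$ is represented by $(n+1)\omega_0$, where $\omega_0$ lifts to $-dd^c\log(1-\|z\|^2)$. The Schwarz lemma gives $T_f(\omega_0,r)\le L(r)$ for every disc, so $\sigma(K_X)\le n+1$.
\end{proof}

\begin{example}\label{hypersurfaces}
Let $X\subset\mathbb P^{n+1}$, $n\ge2$, be a very general hypersurface of degree $d\ge2n+4$. By \cite{Cle86,Ein88}, every curve in $X$ satisfies $2g-2\ge(d-2n-1)\deg C$. Hence
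$$
\frac{K_X\cdot C}{g-1}\le2\,\frac{d-n-2}{d-2n-1}<n+1\le\sigma(K_X).
$$
So the optimal constants of algebraic and of analytic hyperbolicity are different, by a factor at least $(n+1)/2-o(1)$ as $d\to\infty$. In particular, Clemens' inequality cannot be obtained from the curvature of a nondegenerate jet metric. A gap of this kind for very general products of two curves was found in \cite{Ret26}.
\end{example}

For the second theorem we let the radius $r$ vary in Proposition \ref{extremal}(2). The inequality given there says that each extremal disc still has something to gain between the radii $r$ and $1$. This becomes a differential inequality for the maximum.

\begin{proof}[Proof of Theorem \ref{classes}]
The right hand side is continuous in $\omega$, so we may suppose that $\omega-K_X$ contains a K\"ahler form $\eta$. By the Aubin--Yau theorem \cite{Yau78}, the class $\omega$ contains a K\"ahler form with $\Ric(\omega)=-\omega+\eta$. In particular,
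\begin{equation}\label{ricci}
-\Ric(\omega)\le\omega.
\end{equation}
Put $c=nB\cdot\omega^{n-1}/\omega^n$. We may suppose $c>0$ and $\sigma(B)<\infty$. We take for $B$ the harmonic representative, so that $\operatorname{tr}_\omega B=c$ at every point.

For $r$ close to $1$, the number $S(r)=\sup_fT_f(B,r)$ is finite. It follows that $B\cdot C\le0$ for every rational curve $C$, as one sees by restricting a parametrization of $C$ to larger and larger discs in $\mathbb C$.

Fix $0<\delta<c/2n$. For $0<t<1/\delta$ small enough, the form $\chi=\omega+t(B-\delta\omega)$ is K\"ahler and
$$
\chi^n\ge e^a\omega^n,\qquad a=t(c-2n\delta).
$$
Fix such a $t$. Let $V(r)\ge0$ be the supremum over $\mathcal D_x$ of
\begin{align*}
J_r(f)&=T_f(\chi,r)-T_f(\omega,1)\\
&=t\,T_f(B-\delta\omega,r)-\bigl(T_f(\omega,1)-T_f(\omega,r)\bigr).
\end{align*}
The second expression shows that
\begin{equation}\label{coercive}
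J_r(f)\le t\,S(r)-t\delta\,T_f(\omega,1).
\end{equation}
So Remark \ref{compactness} applies to a maximizing sequence. The bubbles in (\ref{gromov}) contribute nonpositively to $T(B-\delta\omega,r)$, and $T(\omega,1)-T(\omega,r)$ is lower semicontinuous by Fatou's lemma. Therefore $V(r)$ is attained by some disc $f$. Writing $y=\log(1/r^2)$, Proposition \ref{extremal} and (\ref{ricci}) give
$$
T_f(\omega,1)-T_f(\omega,r)\ge a-ny.
$$

Now fix $0<q<1$, and put $r'=r^q$ and $s=r/r'$. Then $T_{f_s}(\chi,r')=T_f(\chi,r)$ and $T_{f_s}(\omega,1)=T_f(\omega,s)$. By convexity of $T_f(\omega,\cdot)$ in the logarithm of the radius,
\begin{align*}
V(r^q)\ge J_{r'}(f_s)&=V(r)+T_f(\omega,1)-T_f(\omega,s)\\
&\ge V(r)+(1-q)(a-ny).
\end{align*}
We iterate this along $r_k=r^{q^k}$, and get $V(r_k)\ge k(1-q)a-ny$. Since $L(r_k)=k\log(1/q)+O(1)$, and $V\le tS$ by (\ref{coercive}), we find
$$
\sigma(B)\ge\frac{1-q}{\log(1/q)}\,(c-2n\delta).
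$$
It remains to let $q\to1$ and $\delta\to0$.
\end{proof}

\section{Discs and the boundary of the nef cone}

Recall that the numerical dimension of a nef class $\theta$ is the largest $\nu$ such that $\theta^\nu\ne0$ in cohomology. One then has $\theta^\nu\cdot\kappa^{n-\nu}>0$ for every K\"ahler class $\kappa$.

\begin{proof}[Proof of Corollary \ref{null}]
Under the assumptions of (1), apply Theorem \ref{classes} to $\omega=\kappa+s\theta$ and let $s\to+\infty$. As $n\binom{n-1}\nu=(n-\nu)\binom n\nu$, we obtain, for every class $B$,
\begin{equation}\label{limit}
\sigma(B)\ge B\cdot\gamma_\theta,\qquad\gamma_\theta=(n-\nu)\,\frac{\theta^\nu\cdot\kappa^{n-\nu-1}}{\theta^\nu\cdot\kappa^{n-\nu}}.
\end{equation}
Since $\theta\cdot\gamma_\theta=0$ and $\kappa\cdot\gamma_\theta=n-\nu$, this proves (1).

If $\theta$ is K\"ahler, then $\kappa-t\theta$ contains a negative form for large $t$, and its disc slope is zero. If it is not, by \cite{DP04} there is an irreducible subvariety $Y$ of dimension $p>0$ with $\theta^p\cdot Y=0$. Let $\iota\colon Y'\to X$ be a K\"ahler desingularization of $Y$, and take a K\"ahler class $\kappa'$ on $Y'$ with $\kappa'-K_{Y'}$ nef. Let $\gamma$ be the class given by (\ref{limit}) for $\iota^*\theta$ and $\kappa'$. Discs in $Y'$ give discs in $X$, so that
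$$
\sigma(\kappa-t\theta)\ge\iota^*\kappa\cdot\gamma\qquad\text{for all }t.
$$
The class $\iota^*\kappa$ is nef and of positive volume, so $\iota^*\kappa-\varepsilon\kappa'$ is pseudoeffective for some $\varepsilon>0$ by \cite{DP04}. As $\gamma$ is a positive multiple of a product of nef classes, $\iota^*\kappa\cdot\gamma\ge\varepsilon\,\kappa'\cdot\gamma>0$.
\end{proof}

\subsection{The case of surfaces}

\begin{proof}[Proof of Corollary \ref{surfaces}]
The pseudoeffective classes with $K_X\cdot\gamma=1$ form a compact convex set. So we may suppose that $\gamma$ spans an extremal ray, and that $B\cdot\gamma>0$. By the Zariski decomposition \cite{Bou04}, either $\gamma$ is proportional to an irreducible curve $C$ with $C^2<0$, or $\gamma$ is nef.

In the first case, let $g$ be the geometric genus of $C$. If $g\le1$, an entire curve covering $C$ shows that $\sigma(B)=+\infty$. If $g\ge2$, then $2g-2\le K_X\cdot C$ by adjunction, and we use (\ref{curve}).

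If $\gamma$ is nef and $\gamma^2=0$, the claim is (\ref{limit}) with $\theta=\gamma$ and $\kappa=K_X$. If $\gamma$ is nef and $\gamma^2>0$, then $\gamma$ lies in the interior of the cone. By extremality $h^{1,1}(X)=1$, and we apply Theorem \ref{classes} to $\omega=K_X$.

The last assertion holds because the nef and pseudoeffective cones of a surface are dual.
\end{proof}

\subsection{Stationary measures}\label{measures}

Suppose now that $X$ is hyperbolic. The space $\mathcal H$ of all discs in $X$ is then compact, and $f^*\omega\le D\mu$ for all $f\in\mathcal H$, where $D$ is a constant and $\mu=-dd^c\log(1-|z|^2)$ is the invariant area of $\Delta$. We recall, in the form that we need, the description of $\sigma$ by measures given in \cite{Ret26}.

For $h\in C^0(\mathcal H)$ and $0\le s<1$, let $P_sh(f)$ be the mean value of $h(f\circ\varphi)$ over the automorphisms $\varphi\in\Aut(\Delta)$ with $|\varphi(0)|=s$. A probability measure $m$ on $\mathcal H$ is \emph{stationary} if $m(P_sh)=m(h)$ for all $h$ and $s$. Put
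$$
k_r(z)=\log^+\frac{r^2}{|z|^2},\qquad h_B(f)=B(f'(0)),\qquad B\cdot[m]=m(h_B).
$$
One has $\int k_r\,d\mu=L(r)$ and $T_f(B,r)=\int k_r(z)\,P_{|z|}h_B(f)\,d\mu(z)$. Thus, for $m$ stationary,
\begin{equation}\label{mean}
\int T_f(B,r)\,dm(f)=(B\cdot[m])\,L(r).
\end{equation}
Letting $r\to1$, we see that $B\cdot[m]$ depends only on the class of $B$. This defines a class $[m]\in H^{n-1,n-1}(X,\mathbb R)$. For instance, the uniformizations of a curve $C$ carry a stationary measure of class $C/(g-1)$.

Conversely, choose $\varphi\in\Aut(\Delta)$ at random, with $\varphi(0)$ of law $k_r\,\mu/L(r)$ and with a uniform rotation angle. For $f\in\mathcal H$, call $m_{f,r}$ the law of $f\circ\varphi$. It satisfies $m_{f,r}(h_B)=T_f(B,r)/L(r)$.

\begin{lemma}\label{limits}
If $r_j\to1$, every weak limit of measures $m_{f_j,r_j}$ is stationary.
\end{lemma}

\begin{proof}
We have $m_{f,r}(h)=L(r)^{-1}\int k_r\,\widetilde h\,d\mu$, where $\widetilde h(z)$ is the mean of $h(f\circ\varphi)$ over $\varphi(0)=z$. Replacing $h$ by $P_sh$ replaces $\widetilde h$ by its means over hyperbolic circles of a fixed radius, and this operation is self-adjoint for $\mu$. The function $k_r$ is harmonic off $\{0\}\cup\{|z|=r\}$, so it equals its circular means outside a hyperbolic neighbourhood of that set of fixed width. The integral of $k_r\,d\mu$ over such a neighbourhood is bounded independently of $r$. Hence $|m_{f,r}(P_sh)-m_{f,r}(h)|\le C_s\sup|h|/L(r)$.
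\end{proof}

\begin{proposition}\label{stationary}
Let $X$ be hyperbolic. A class $\gamma$ is the class of a stationary measure if and only if $B\cdot\gamma\le\sigma(B)$ for all $B$. In particular, this is so for the classes $n\,\omega^{n-1}/\omega^n$ of Theorem \ref{classes} and for the classes $\gamma_\theta$ of \textup{(\ref{limit})}.
\end{proposition}

\begin{proof}
The classes $[m]$ form a compact convex set. Its support function is $\sigma$, by (\ref{mean}) and Lemma \ref{limits}.
\end{proof}

\section{Green--Griffiths locus and bidiscs}

Let $X$ be projective and $A$ an ample line bundle, with curvature form $\omega>0$. Following \cite{DR13}, $GG(X)$ is the set of points at which, for each $k$, there is a nonconstant $k$-jet annihilated by all the sections of the bundles $E^{GG}_{k,m}T_X^*\otimes A^{-1}$, $m\ge1$. We begin with the easy half of the relation with bidiscs.

\begin{lemma}\label{vanishing}
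Let $X$ be hyperbolic and $\Psi\colon\Delta\times\Delta\to X$ holomorphic, with $\partial_z\Psi(0,w)\ne0$ for all $w$. If $f=\Psi(0,\cdot)$ has unbounded characteristic $T_f(\omega,r)$, then $f(\Delta)\subset GG(X)$.
\end{lemma}

\begin{proof}
Evaluate a jet differential with values in $A^{-1}$ on the jets at $z=0$ of the discs $\Psi(\cdot,w)$. We get a holomorphic section of $f^*A^{-1}$, which is bounded since $\mathcal H$ is compact. If it were not identically zero, Jensen's formula would bound $T_f(\omega,r)$.
\end{proof}

\begin{remark}
Every point of a bounded symmetric domain of rank at least two lies on a totally geodesic bidisc. So the lemma gives back the theorem of \cite{DR13} that $GG(X)=X$ for compact quotients of such domains.
\end{remark}

From now on, let $\pi\colon Z\to X$ and $\F$ be as in Theorem \ref{bidisc}. The leaves are immersed in $X$ by $\pi$, so they are all hyperbolic. We endow them with the metric induced by $|dz|^2/(1-|z|^2)^2$. Two facts about it will be used: on a compact foliated manifold with hyperbolic leaves this Poincar\'e metric is continuous \cite{Can93}, and on a compact K\"ahler manifold the dual metric on $K_\F$ has positive curvature in the sense of currents \cite[Theorem 6.1]{Bru10}.

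We write this curvature as $\Omega=\theta+dd^cu\ge0$, with $\theta$ smooth and $u$ continuous. In particular, $K_\F$ is nef. For a disc $g$ in $Z$, the positive measure $g^*\Omega$ is well defined and has no atoms, and $|T_g(\Omega,r)-T_g(\theta,r)|\le2\sup|u|$.

The first step is to find a disc on which $\Omega$ vanishes. Local arguments would not suffice for this: there are degenerate positive currents with continuous potentials whose support contains no disc at all \cite{Duj10}.

\begin{proposition}\label{nulldisc}
If $K_\F$ is not ample, there is a disc $g\colon\Delta\to Z$ with $g^*\Omega=0$ and $\limsup_{r\to1}T_{\pi\circ g}(\omega,r)/L(r)>0$.
\end{proposition}

\begin{proof}
For large $N$, the class $\kappa=K_\F+N\pi^*A$ is K\"ahler. By Corollary \ref{null}(2), there is $c>0$ such that $\sigma(\pi^*\omega-j\theta)>c$ for all $j\ge1$. So there are discs $g_j$ in $Z$ and radii $r_j\to1$ with
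$$
T_{g_j}(\pi^*\omega,r_j)-j\,T_{g_j}(\Omega,r_j)\ge c\,L(r_j).
$$
As $g_j^*\pi^*\omega\le D\mu$, it follows that $T_{g_j}(\Omega,r_j)\le D\,L(r_j)/j$.

Choose $\rho_j<r_j$ with $L(r_j)-L(\rho_j)\to\infty$ and $L(\rho_j)/L(r_j)\to1$. Then $T_{g_j}(\pi^*\omega,\rho_j)\ge(c-o(1))L(\rho_j)$. By Lemma \ref{limits}, a subsequence of the measures $m_{\pi\circ g_j,\rho_j}$ converges to a stationary measure $m$ on $\mathcal H$ with $\omega\cdot[m]\ge c$. By (\ref{mean}) and Fatou's lemma, there is $f$ in the support of $m$ with $\limsup T_f(\omega,r)/L(r)\ge c$. We shall lift $f$ to $Z$.

Fix $s<1$, and let $\varphi$ be the random automorphism of Subsection \ref{measures} for the radius $\rho_j$. The expectation of $T_{g_j\circ\varphi}(\Omega,s)$ is
$$
\frac1{L(\rho_j)}\int_\Delta(k_{\rho_j}*k_s)\,g_j^*\Omega,
$$
where $*$ is the convolution of radial functions on the hyperbolic disc. Since $k_{\rho_j}$ is bounded by the superharmonic function $\log(1/|z|^2)$, we have $k_{\rho_j}*k_s\le L(s)\log(1/|z|^2)$. For large $j$ this convolution is supported in $\{|z|\le r_j^2\}$, where $\log(1/|z|^2)\le2k_{r_j}$. The expectation is thus at most $2L(s)\,T_{g_j}(\Omega,r_j)/L(\rho_j)$, which tends to zero.

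Every neighbourhood of $f$ has positive $m$-measure. By Markov's inequality and a diagonal argument we find, along a subsequence, automorphisms $\varphi_j$ such that the discs $\widetilde g_j=g_j\circ\varphi_j$ satisfy
$$
\pi\circ\widetilde g_j\to f,\qquad T_{\widetilde g_j}(\Omega,s)\to0\quad\text{for all }s<1.
$$
In particular $T_{\widetilde g_j}(\kappa,s)$ is bounded for each $s$, so the areas of the $\widetilde g_j$ are locally bounded. A subsequence converges outside a discrete set to a disc $g$, and $\pi\circ g=f$. By continuity of the potentials, $g^*\Omega$ vanishes outside this discrete set. As it has no atoms, it is zero.
\end{proof}

The second step is a rigidity statement in the spirit of Nishino and Yamaguchi, see \cite{Yam81}. We give a direct proof.

\begin{proposition}\label{product}
Let $g\colon\Delta\to Z$ be a disc with $g^*\Omega=0$. Then there is a holomorphic map $\Phi\colon\Delta\times\Delta\to Z$ such that $\Phi(0,\cdot)=g$ and each $\Phi(\cdot,w)$ is the universal covering of a leaf.
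\end{proposition}

\begin{proof}
The Poincar\'e metric on $g^*T_\F$ is flat, so this bundle has a holomorphic section $\xi$ of norm one. Let $\Phi(\cdot,w)$ be the universal covering of the leaf through $g(w)$, normalized by $\Phi(0,w)=g(w)$ and $\partial_z\Phi(0,w)=\xi(w)$. These coverings form a normal family, because the Poincar\'e metric is continuous. Any limit as $w\to w_0$ maps $\Delta$ to the leaf through $g(w_0)$ with derivative $\xi(w_0)$, so it is $\Phi(\cdot,w_0)$ by the Schwarz lemma. Hence $\Phi$ is continuous.

Fix $w_0$. Using a flow box, choose a holomorphic map $\Psi(y,w)$ near $(0,w_0)$, tangent to $\F$ in the variable $y$, with $\Psi(0,w)=g(w)$ and $\partial_y\Psi(0,w)=\xi(w)$. Then $\Psi(y,w)=\Phi(v(y,w),w)$ near $(0,w_0)$, where
$$
v(y,w)=y+\sum_{j\ge2}a_j(w)\,y^j
$$
is continuous, and holomorphic in $y$. Since $\Omega\ge0$, the logarithm of the squared Poincar\'e norm of $\partial_y\Psi$, namely
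$$
\phi=\log|\partial_yv|^2-2\log(1-|v|^2),
$$
is plurisubharmonic in $(y,w)$.

We prove by induction on $j$ that $a_j$ is holomorphic. If $a_2,\dots,a_{j-1}$ are, we may take $y+\sum_{i<j}a_iy^i$ as a new coordinate near $y=0$, so that $v=y+a_j(w)y^j+O(y^{j+1})$. Put $\phi_0(y)=-2\log(1-|y|^2)$. Then
$$
\partial_y(\phi-\phi_0)=j(j-1)\,a_j(w)\,y^{j-2}+O(|y|^{j-1}).
$$
Moreover, $v=y(1+\epsilon)$ where $\epsilon=O(y^{j-1})$ is holomorphic in $y$. Both $\operatorname{Re}\epsilon$ and $\log|\partial_yv|^2$ have mean value zero on the circle $|y|=\tau$. So the mean value of $\phi-\phi_0$ on this circle is $O(\tau^{2j})$, locally uniformly in $w$.

Convolve in the variable $w$ with a smooth nonnegative kernel of mass one, and denote the result by a tilde. The function $\widetilde\phi$ is smooth and plurisubharmonic, hence
$$
|\widetilde\phi_{y\bar w}|^2\le\widetilde\phi_{y\bar y}\,\widetilde\phi_{w\bar w}\le C\,\widetilde\phi_{w\bar w}.
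$$
Take mean values on $|y|=\tau$, letting the derivatives in $w$ fall on the kernel. We get
$$
j^2(j-1)^2\,|\partial\widetilde a_j/\partial\bar w|^2\,\tau^{2j-4}+O(\tau^{2j-3})\le O(\tau^{2j}).
$$
Letting $\tau\to0$, we see that $\widetilde a_j$ is holomorphic for every kernel. Thus $a_j$ is holomorphic.

It follows that $v$ is holomorphic, and so is $\Phi$ near $\{0\}\times\Delta$. To propagate this, fix $(z_1,w_0)$. Cover the segment $[0,z_1]$ by a chain of small discs $U_i$, and take a small disc $W\ni w_0$, in such a way that each $\Phi(U_i\times W)$ lies in a chart. In this chart, the integral of $\Phi(z,w)\,dw$ over a loop in $W$ is a holomorphic function of $z\in U_i$. If it vanishes on an open subset of $U_i$, it vanishes on $U_i$. By Morera's theorem and induction along the chain, $\Phi$ is holomorphic near $(z_1,w_0)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{bidisc}]
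If $K_\F$ is not ample, Propositions \ref{nulldisc} and \ref{product} give (2). Conversely, suppose that (2) holds and put $g=\Phi(0,\cdot)$. Then $\partial_z\Phi(0,\cdot)$ is a holomorphic section of $g^*T_\F$ of norm one, so $T_g(K_\F,r)$ is bounded. Since $T_g(\pi^*\omega,r)$ is unbounded, $K_\F$ is not ample. The last assertion is Lemma \ref{vanishing}, applied to $\pi\circ\Phi$.
\end{proof}

\section{Final remarks on the constants and on the equality case}

The constant of Theorem \ref{main} is optimal. We have not been able to determine the optimal one in Theorem \ref{classes}: ball quotients show that $n$ cannot be replaced by anything larger than $n+1$. Likewise, let $X=X_1\times X_2$, where $X_1$ is a ball quotient of dimension $n-\nu$ and $\theta=K_{X_2}$ is ample on $X_2$. Then $\sigma(K_X-t\theta)=n-\nu+1$ for $t\ge1$, so the bound of Corollary \ref{null}(1) is within $1$ of the best possible. For $n=2$ and $\nu=1$, the same example shows that Corollary \ref{surfaces} can be improved at most by a factor $2$. In dimension at least three, our lower bound in Corollary \ref{null}(2) depends on the subvariety on which $\theta$ degenerates.

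Cho, Miyaoka and Shepherd-Barron \cite{CMS02} proved that $\mathbb P^n$ is the only Fano manifold on which Mori's bound cannot be improved. We do not know whether the dual statement holds.

\begin{question}
Let $X$ be a projective manifold with $K_X$ ample and $\sigma(K_X)=n+1$. Is $X$ a ball quotient?
\end{question}

Finally, Theorem \ref{bidisc} is not a full converse to the results of \cite{DR13}. It leaves aside singular foliations, and the bidiscs it provides are transcendental. One would like to close them up, and to show that the Green--Griffiths locus of a hyperbolic manifold, defined by means of regular jets, is the closure of the images of products of curves and of locally symmetric varieties of higher rank.

\end{document}
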